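\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{geometry}

\newtheorem{satz}{Theorem}[section]
\newtheorem{bem}[satz]{Remark}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{bei}[satz]{Example}
\newtheorem{pro}[satz]{Proposition}
\numberwithin{equation}{section}

\newcommand\Qn{\mathbb{Q}}
\newcommand\Zn{\mathbb{Z}}
\newcommand\Nn{\mathbb{N}}
\newcommand\Cn{\mathbb{C}}
\newcommand\ee{\mathrm{e}}
\newcommand\bx{\mathbf{x}}
\newcommand\Ob{\bar\Omega}
\newcommand\ISE{\mathsf{S}}
\newcommand{\Sc}[2]{\langle #1,#2\rangle}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title{On the Betti numbers of Kronecker moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit shape of the Betti numbers of the moduli spaces of the $m$-Kronecker quiver, for every $m\geq 3$ and along every rational direction in the cone of imaginary roots. While the dimension grows like $n^2$, the cohomology concentrates in a window of width $n^{5/4}$ around the middle degree. The limit law is not Gaussian, and it depends neither on $m$ nor on the direction. It is the law of the centre of mass of the integrated super-Brownian excursion, whose moments are governed by the first Painlev\'e equation.
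\end{abstract}
\maketitle

\section{Introduction}
\noindent The Poincar\'e polynomials of moduli spaces of quiver representations can be computed from the Harder--Narasimhan recursion \cite{rei03} or from the degeneration formula of \cite{mps}. Both lead to alternating sums, from which it is hard to see what the cohomology looks like for large dimension vectors. The basic test case is the Kronecker quiver $K(m)$ with $m\geq3$ arrows, where most work has concerned the total size of the cohomology. Weist obtained exponential lower and upper bounds for the Euler characteristic \cite{wei,wei2}. Okada \cite{oka} recently proved Douglas' conjecture that its growth rate is a continuous function of the slope.

Here we ask how the cohomology is distributed among the degrees. In physics this is the distribution of spin among BPS states of large charge, see \cite{glmmn}. Limit laws of this kind are known for several other families. The Airy distribution occurs for non-commutative Hilbert schemes \cite{rei05}, the Gumbel distribution for Hilbert schemes of points in the plane \cite{hrv}, and the Gaussian for $\overline{\mathcal M}_{0,n}$ \cite{ck}. For Kronecker moduli spaces we know of no earlier determination of the width or the shape, in any direction.

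Let $(a,b)$ be coprime with $mab-a^2-b^2>0$, let $c\in\Zn^2$ be arbitrary and put $d=c+n(a,b)$. Let $b_i(d)$ be the Betti numbers of the moduli space $M_d$ and $\chi_d$ their sum. If $d$ is not coprime, we use intersection cohomology. Our main result, Theorem \ref{main}, states that there is a constant $\sigma>0$, depending only on $m$ and $(a,b)$, such that for all real $x$
\[\lim_{n\to\infty}\ \frac1{\chi_d}\sum_{i\,\leq\,\dim M_d+x\sigma n^{5/4}}b_i(d)=\mathbb P(\ISE\leq x).\]
Here $\ISE$ is the centre of mass of Aldous' integrated super-Brownian excursion \cite{ald,cj}. All moments converge as well. Corollary \ref{local} gives the asymptotics of the individual Betti numbers in this window, away from its centre.\\

The third section shows that the logarithms of the wall-crossing functions attached to imaginary roots have non-negative coefficients. This rests on a comparison between the low degree cohomology of $M_e$ and that of $M_{2e}$.

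In the fourth section we turn the wall-crossing formula into a finite system of $q$-difference equations. The unknowns are four quantum cluster variables \cite{bz}, expanded in a chamber next to the chosen ray as in \cite{ghkk}. At $q=1$ the system describes a one-parameter family of rational curves on a symplectic surface. For slope one, $q$-difference equations were found by a different method in \cite{acmr}. At $q=1$, algebraic equations and the resulting asymptotics were studied in examples in \cite{glmmn,mai}.

The fifth section contains the main step. We describe all double points of these curves by a single power series with non-negative coefficients. It follows that the family first degenerates by acquiring exactly one cusp, and that this cusp is ordinary.

In the last section we expand at the cusp, obtain the first Painlev\'e equation and deduce the limit law. The idea of getting this equation from a commutation relation is taken from two-dimensional gravity \cite{dou}. The same equation is known to govern the Gromov--Witten invariants of local curves in large degree \cite{cgmps}; see also \cite{gtx}.

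\section{Recollections and Notation}\label{notation}
\noindent This section fixes the notation and states the results that we quote. Background on quiver moduli can be found in \cite{rei08}. Throughout $m\geq3$, and cohomology has rational coefficients.

A dimension vector $d=(d_1,d_2)$ of $K(m)$ lists the dimensions at the source and at the sink. We put $|d|=d_1+d_2$ and
\[\Sc de=d_1e_1+d_2e_2-md_1e_2,\qquad \det(d,e)=d_1e_2-d_2e_1,\]
and we call $d_2/d_1\in[0,\infty]$ the slope of $d$. A representation is stable (resp.\ semistable) if all its proper non-zero subrepresentations have larger (resp.\ no smaller) slope. The semistable representations of one slope form an abelian category whose simple objects are the stable ones. We write $R^{sst}_d$ for the semistable locus in the representation space, $G_d$ for the base change group and $M_d$ for the projective quotient \cite{kin}.

We call $d$ imaginary if $\Sc dd<0$, that is, if its slope lies between the roots $m_1<m_2$ of $s^2-ms+1$. Then stable representations exist and $\dim M_d=1-\Sc dd$, see \cite{kac,sch}. Every other $d$ which admits a stable representation has $\Sc dd=1$, and $M_d$ is a point. We call such a vector real. For real or imaginary $d$ let
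\[b_i(d)=\dim IH^i(M_d),\qquad \Omega_d(v)=\sum_ib_i(d)v^{i-\dim M_d},\qquad \chi_d=\Omega_d(1),\]
and let $\Omega_d=0$ otherwise. For coprime $d$ the variety $M_d$ is smooth, and these are its ordinary Betti numbers. We have $\Omega_d(v)=\Omega_d(v^{-1})$, and transposition gives $\Omega_{(d_1,d_2)}=\Omega_{(d_2,d_1)}$. With $[k]=(v^k-v^{-k})/(v-v^{-1})$ we define
\begin{equation}\label{rational}
\Ob_d(v)=\sum_{d=je}\frac{(-1)^{(j-1)\Sc ee}}{j\,[j]}\,\Omega_e(v^j).
\end{equation}

Let $\xi,\eta$ be variables, $x=\xi^m$, $y=\eta^m$ and $\bx^d=x^{d_1}y^{d_2}$ for $d\in\frac1m\Zn^2$. Besides the commutative product we use the product
\[\bx^d*\bx^e=v^{m\det(d,e)}\bx^{d+e}.\]
For primitive $d\in\Nn^2$ put $H_d=\sum_{k\geq1}\Ob_{kd}\,\bx^{kd}/(v-v^{-1})$. In particular $\mathsf E(x)=\exp H_{(1,0)}$ and $\mathsf E(y)=\exp H_{(0,1)}$ are quantum dilogarithms. The first part of the following theorem combines \cite{rei03} and \cite{mr}. The second is the PBW theorem of \cite[Theorems A and C]{dm}.

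\begin{satz}\label{quoted}
\begin{enumerate}
\item The numbers $b_i(d)$ vanish for odd $i$. Moreover $\mathsf E(x)*\mathsf E(y)$ is the $*$-product of the $\exp H_d$ over all primitive $d$, with slopes decreasing from left to right.
\item Let $d$ be primitive and imaginary, $N=-\Sc dd$ and $\mathcal H_l=H^*_{G_{ld}}(R^{sst}_{ld})$. The Hall product $\mathcal H_l\otimes\mathcal H_j\to\mathcal H_{l+j}$ is the push-forward from the stack of short exact sequences with quotient of dimension $jd$. It raises the degree by $2Nlj$. After shifting the degrees in $\mathcal H_l$ by $-Nl^2$, the algebra $\bigoplus_l\mathcal H_l$ has a filtration whose associated graded algebra is free supercommutative on the spaces $IH^*(M_{ld})\otimes\Qn[\mathsf u]\subseteq\mathcal H_l$, where $l\geq1$ and $\deg\mathsf u=2$.
\end{enumerate}
\end{satz}

We also recall that $H^*(BG_{ld})\to\mathcal H_l$ is onto, because the Harder--Narasimhan stratification is equivariantly perfect. About the limit law we need only the following facts, see \cite[Sections 3 and 4]{cj}.

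\begin{satz}\label{ise}
Put $a_0=-1/2$, $a_1=1$ and $a_g=2(5g-4)(5g-6)a_{g-1}+\sum_{i=1}^{g-1}a_ia_{g-i}$ for $g\geq2$. The random variable $\ISE$ is symmetric with
\[\mathbb E\,\ISE^{2g}=\frac{(2g)!\,\sqrt\pi\;a_g}{2^{(9g-4)/2}\,\Gamma((5g-1)/2)},\]
and these moments determine its law. It is a mixture of centred Gaussians of positive variance. In particular it has a density $\varrho$ which is continuous and positive away from $0$.
\end{satz}

\section{Positivity of the wall-crossing functions}\label{positivity}
\noindent For primitive $d$ put $h_d(s)=\sum_{k\geq1}k\,\Ob_{kd}(1)s^k$. If $d$ is real, then $h_d(s)=\log(1+s)$. We show that the signs in \eqref{rational} do no harm if $d$ is imaginary. The stratification in the next proof is modelled on the one used for framed moduli spaces in \cite{er}.

\begin{lem}\label{double}
For every imaginary $e$ we have $\chi_{2e}\geq\chi_e/3$.
\end{lem}
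\begin{proof}
Write $e=kd$ with $d$ primitive, and put $N=-\Sc dd$ and $L=Nk^2$. Subobjects and quotients are taken in the category of semistable representations of this slope. Fix a stable $S$ of dimension $e$. For $0\leq l\leq k$ let $Y_l$ be the space of block triangular representations
\[0\to X\to E\to S\to0,\qquad X\in R^{sst}_{ld}.\]
It is a $G_{ld}$-equivariant vector bundle over $R^{sst}_{ld}$. From $Y_k$ we remove the closed set where $\Hom(S,E)\neq0$. On this set $X\cong S$ or the sequence splits, so it has codimension at least $L$.

Consider the subobjects $X'\subseteq X$ for which $E/X'\to S$ splits. They are closed under intersection, since $S$ has no non-zero map to an object of smaller dimension. Let $X'$ be the least one, and let $E'\subseteq E$ be the unique subobject with $E'\cap X=X'$ and $E'+X=E$. We stratify $Y_l$ by the dimension $jd$ of $X/X'$. Here $j<k$, and we denote the open stratum $j=0$ by $Y_l^0$.

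As for Harder--Narasimhan strata, the $j$-th stratum is smooth and agrees, as a quotient stack and up to affine bundles, with $Y^0_{l-j}\times R^{sst}_{jd}$. Its normal bundle has fibres $\Ext^1(E',X/X')$ of dimension $Nj(k+l-j)$, on which the scalars of $X/X'$ act with weight one. By the criterion of \cite[Section 13]{ab} the stratification is equivariantly perfect. So restriction to $Y_l^0$ is onto in equivariant cohomology. Moreover the Poincar\'e series $\pi_l$ of $\mathcal H_l$ and $\pi_l^0$ of $H^*_{G_{ld}}(Y^0_l)$, in a variable $q$ marking degree two, satisfy
\[\pi_l=\sum_{j=0}^lq^{Nj(k+l-j)}\pi^0_{l-j}\pi_j .\]
This holds exactly for $l<k$, and in degrees at most $2L-2$ for $l=k$. Put $\pi(s)=\sum_lq^{-Nl^2/2}\pi_ls^l$. In the same range, $q^{-Nl^2/2}\pi^0_l$ is then the coefficient of $s^l$ in $\pi(s)/\pi(q^{Nk}s)$. By Theorem \ref{quoted}(2) this quotient is the Hilbert series of the free supercommutative algebra on the spaces $IH^*(M_{jd})\otimes\Qn[\mathsf u]/(\mathsf u^{Nkj})$. Hence
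\[\dim H^{2L-2}_{G_e}(Y_k^0)\geq\sum_{i<L}b_{2i}(e).\]

The map $Y^0_k\to R^{sst}_{2e}$ induces a surjection $\mathcal H_{2k}\to H^*_{G_e}(Y^0_k)$ in degree $2L-2$, because $H^*(BG_{2e})\to H^*(BG_e)$ is onto. By Theorem \ref{quoted}(2), $\mathcal H_{2k}$ is spanned by $IH^*(M_{2e})\otimes\Qn[\mathsf u]$ and the products $\mathcal H_{2k-j}\cdot\mathcal H_j$ with $0<j\leq k$. Those with $j=k$ have degree at least $2L$. Those with $j<k$ are supported on the representations having a quotient of dimension $jd$. For $E\in Y_k$ such a quotient has the form $X/X'$ with $E/X'$ split, so these products vanish on $Y^0_k$. Since $\dim M_e=L+1$, we get
\[\chi_{2e}\geq\sum_{i<L}b_{2i}(2e)\geq\sum_{i<L}b_{2i}(e)=\chi_e-b_0(e)-b_2(e).\]
We have $b_0(e)=1$, and $b_2(e)\leq1$ because $\mathcal H_k$ has dimension at most two in degree two. Thus $\chi_{2e}\geq\max(1,\chi_e-2)\geq\chi_e/3$.
\end{proof}

\begin{kor}\label{logpos}
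If $d$ is primitive and imaginary, then $h_d$ has non-negative coefficients. For every primitive $d$ the series $\exp h_d$ has non-negative coefficients.
\end{kor}
\begin{proof}
We have $h_d(s)=\sum_{j,k\geq1}(-1)^{(j-1)k\Sc dd}\,k\chi_{kd}\,s^{jk}/j$. A negative term has $j$ even and $k$ odd. It is outweighed by the term $4k\chi_{2kd}\,s^{jk}/j$ belonging to the pair $(j/2,2k)$. If $d$ is not imaginary, then $\exp h_d$ is $1+s$ or $1$.
\end{proof}

The real vectors will be handled by the following observation.

\begin{lem}\label{system}
Consider a system $\psi_i=h_i\big(\mathbf m_i\exp\sum_j\beta_{ij}\psi_j\big)$. Here the $\beta_{ij}\geq0$ are real, the $\mathbf m_i$ are non-constant monomials with finitely many of each degree, and the $h_i$ are power series without constant term. Assume that each $h_i$ has non-negative coefficients, or else equals $\log(1+s)$ and has $\beta_{ii}\geq1$. Then the unique formal solution has non-negative coefficients. If the system has a non-negative numerical solution at positive values of the variables, then the formal solution converges there and is bounded by it.
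\end{lem}
\begin{proof}
The equation $\psi=\log(1+s\ee^\psi)$ is equivalent to $\psi=-\log(1-s)$. So we may assume that all $h_i$ have non-negative coefficients. Both claims then follow by iterating the system from $\psi=0$.
\end{proof}

\section{A family of rational curves}\label{curves}
\noindent From now on we fix a primitive imaginary vector $D=(a,b)$ and put
\[N=mab-a^2-b^2>0,\qquad\theta(d)=\det(d,D)=bd_1-ad_2.\]
Note that $ma>b$, $mb>a$ and $(ma-b)(mb-a)-ab=mN$. Choose $d^0\in\Zn^2$ with $\theta(d^0)=1$, and set $z=\bx^{d^0}=\ee^p$ and $T=\bx^D=\ee^t$. Then $\bx^d=z^{\theta(d)}T^{n(d)}$ for a linear form $n$, and $\det(d,e)=\theta(d)n(e)-n(d)\theta(e)$. We write $\partial=\partial/\partial p$ and $\delta=\partial/\partial t$.

Split the product of Theorem \ref{quoted}(1) as $\mathsf E(x)*\mathsf E(y)=A_-*A_+$, where $A_-$ contains the factors with $\theta(d)<0$ and $A_+$ those with $\theta(d)\geq0$. We define
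\begin{align*}
X_0&=A_-^{-1}*\eta^{-1}*A_-=\eta^{-1}P_0,&X_1&=A_-^{-1}*\xi*A_-=\xi P_1,\\
X_2&=A_+*\eta*A_+^{-1}=\eta P_2,&X_3&=A_+*\xi^{-1}*A_+^{-1}=\xi^{-1}P_3.
\end{align*}
The $P_k$ are power series in $x,y$ with constant term $1$. Expanding into iterated commutators, we find that the coefficient of $\bx^d$ in $P_1$ is
\begin{equation}\label{lie}
\sum\frac1{\prod_\nu r_\nu!}\prod_{i=1}^r\Ob_{d^i}\,\big[d^i_2+m\det(d^1+\dots+d^{i-1},d^i)\big].
\end{equation}
The sum runs over the decompositions $d=d^1+\dots+d^r$ with $\theta(d^i)<0$ and weakly decreasing slopes, and $r_\nu$ is the number of parts of slope $\nu$. The other $P_k$ have similar expansions. So all $P_k$ are regular at $v=1$ and invariant under $v\mapsto v^{-1}$.

\begin{lem}\label{exchange}
We have
\[X_0*X_2=1+vX_1^{*m},\qquad X_3*X_1=1+v^{-1}X_2^{*m},\qquad X_1*X_2=v^{2/m}X_2*X_1.\]
The exponents of $z$ in $P_0-1$, $P_1-1$, $P_2$ and $P_3$ lie in $[b-ma,-1]$, $[-a,-1]$, $[0,b]$ and $[0,mb-a]$ respectively.
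\end{lem}
\begin{proof}
A direct calculation gives $\mathsf E(x)*\eta*\mathsf E(x)^{-1}=\eta*(1+vx)$ and $\mathsf E(y)^{-1}*\xi*\mathsf E(y)=\xi*(1+v^{-1}y)$. Therefore
\[X_2=A_-^{-1}*\eta*(1+vx)*A_-,\qquad X_1=A_+*\xi*(1+v^{-1}y)*A_+^{-1},\]
and the relations follow. The bounds $-1$ and $0$ hold by definition. The other four follow by solving the first two relations for $X_2$, $X_1$, $X_0$ and $X_3$, in this order.
\end{proof}

Let $f$ be the vector of the $m(a+b)+2$ coefficients of the powers of $z$ listed in the lemma. Its entries are Laurent series in $T$. Until the end of Section \ref{cusp} we put $v=1$. The first two relations become
\begin{equation}\label{classical}
P_0P_2=1+xP_1^m,\qquad P_1P_3=1+yP_2^m.
\end{equation}
Comparing powers of $z$ gives $(ma+1)+(mb+1)$ equations $F(t,f)=0$, as many as there are unknowns. We write $J=\partial F/\partial f$.

The homogeneous components of the $P_k$ with respect to $\theta$ converge for small $x,y$. This follows from the implicit function theorem, since the linearization of \eqref{classical} at $x=y=0$ is $\dot P_0+\dot P_2=\dot P_1+\dot P_3=0$. Thus the radius of convergence $\rho$ of $f$ is positive.

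At $v=1$ conjugation by $\exp(-H_d)$ becomes the ring automorphism
\[\Phi_d:\ \bx^e\mapsto\bx^e\exp\big(m\det(e,d)\,h_d(\bx^d)\big).\]
The next lemma is a case of the positivity of theta functions \cite{ghkk}. We include the short proof.

\begin{lem}\label{Ppos}
The series $P_1$ and $P_2$ have non-negative coefficients.
\end{lem}
\begin{proof}
Apply the $\Phi_d$ in order of decreasing slope. This carries $\xi$ to $\xi(1+y)$ and $\eta(1+x)$ to $\eta$, and $X_1$ and $X_2$ occur at an intermediate stage. We show by induction on $|e|$ that the coefficient of $\bx^e$ is non-negative at every stage. The integer $m\det(e,d)$ is first non-negative and then non-positive. By Corollary \ref{logpos} and the induction hypothesis, the coefficient first increases weakly and then decreases weakly. Its initial and final values are non-negative.
\end{proof}

Put $h=h_D(T)$. The coefficients of $z^0$ in $P_2$ and $P_3$ are $\ee^{ah}$ and $\ee^{bh}$. By Corollary \ref{logpos} and Pringsheim's theorem, $h$ converges for $|T|<\rho$. By \eqref{classical}, the coefficients of the highest and the lowest admissible power of $z$ in each $P_k$ are products of powers of $T$ and $\ee^h$. We call them the extreme coefficients. They do not vanish for $0<|T|<\rho$.

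Let $\mathcal X\subset\Cn^4$ be the surface $X_0X_2=1+X_1^m$, $X_1X_3=1+X_2^m$, and put $\ell_k=\log X_k$. Where $X_2\neq0$, it is an open part of the smooth hypersurface given by the second equation, and similarly where $X_1\neq0$. These two sets cover $\mathcal X$. Taking residues, we see that
\[\omega=d\ell_1\wedge d\ell_2=d\ell_0\wedge d\ell_1\]
is holomorphic and nowhere zero. A solution $(t,f)$ of $F=0$ defines a curve $\gamma=(X_0,\dots,X_3)$ in $\mathcal X$, parametrized by $z\in\Cn^*$. It is multivalued, but its branches differ by automorphisms of $(\mathcal X,\omega)$. A cusp is a zero of $\partial\gamma$.

\begin{lem}\label{linear}
Let $(t,f)$ be a solution of $F=0$ with non-zero extreme coefficients.
\begin{enumerate}
\item If $(\dot t,\dot f)$ solves the linearized equations and $V$ is the corresponding vector field along $\gamma$, then $\omega(\partial\gamma,V)=\dot t/m^2$.
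\item The kernel of $J$ consists of the holomorphic vector fields $\varphi\,\partial\gamma$, where $\varphi$ is a rational function of $z$ which is finite at $0$ and vanishes at $\infty$. In particular, $J$ is invertible if and only if $\gamma$ has no cusp.
\end{enumerate}
\end{lem}
\begin{proof}
The function $\omega(\partial\gamma,V)$ is single-valued and holomorphic on $\Cn^*$. It is bounded near $0$, since the logarithmic derivatives of the $X_k$ are. Near $\infty$ we have $P_0,P_1=1+O(1/z)$. Since $d\log\xi\wedge d\log\eta=m^{-2}dp\wedge dt$, the function tends to $\dot t/m^2$. So it is constant.

If $\dot t=0$, then $V=\varphi\,\partial\gamma$ with $\varphi=\dot\ell_1/\partial\ell_1$, and this function has the stated properties. Conversely, such a vector field is tangent to $\mathcal X$ and respects the bounds of Lemma \ref{exchange}.
\end{proof}

Taking $V=\delta\gamma$, we see that there is no cusp for $0<|T|<\rho$.\\

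Next we describe the two ends of the curve. The group $\Cn^*$ acts on points $\zeta=(\xi,\eta)$ by $s\cdot\zeta=(s^b\xi,s^{-a}\eta)$. This fixes $T$ and multiplies $z$ by $s^m$. For a point $\zeta$ near $z=\infty$ and a point $\zeta'$ near $z=0$ we introduce the new coordinates
\[\bar\zeta=P_1(\zeta)^{1/b}\cdot\zeta,\qquad\bar\zeta'=P_2(\zeta')^{-1/a}\cdot\zeta',\]
and we write $\bar x,\bar y,\bar z$ and so on for the corresponding monomials.

\begin{pro}\label{ends}
There are power series $B,C$ in the monomials $\bar\bx^d$ with $\theta(d)<0$ and $B',C'$ in the monomials $\bar\bx'^{\,d}$ with $\theta(d)\geq0$, with non-negative coefficients and without constant terms, such that
\begin{align*}
\zeta&=\ee^{-C}\cdot\bar\zeta,&X_1(\zeta)&=\bar\xi,&X_2(\zeta)&=(1+\bar x)\,\bar\eta\,\ee^{B},\\
\zeta'&=\ee^{C'}\cdot\bar\zeta',&X_2(\zeta')&=\bar\eta',&X_1(\zeta')&=(1+\bar y')\,\bar\xi'\,\ee^{B'}.
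\end{align*}
\end{pro}
\begin{proof}
The first row holds with $C=\frac1b\log P_1$ and $B=\frac ab\log P_1-\log P_0$. Let $d,e$ run over the primitive vectors with $\theta<0$. Composing the $\Phi_d$, we obtain
\[\log P_1=\sum_dd_2\psi_d,\qquad\log P_0=\sum_dd_1\psi_d,\qquad\psi_d=h_d\Big(\bx^d\exp\sum_{e}m\det(d,e)\psi_e\Big),\]
where the last sum is over the $e$ of smaller slope than $d$. So $C=\sum d_2\psi_d/b$ and $B=\sum|\theta(d)|\psi_d/b$. Now substitute $\bx^d=\bar\bx^dP_1^{m|\theta(d)|/b}$. Using $|\theta(d)|e_2+b\det(d,e)=|\theta(e)|d_2$, we find
\[\psi_d=h_d\Big(\bar\bx^d\exp\sum_e\beta_{de}\psi_e\Big),\qquad\beta_{de}=\frac mb\min\big(|\theta(d)|e_2,\ |\theta(e)|d_2\big),\]
where the sum is now over all $e$.

If $d$ is real, then its slope exceeds $m_2$ and $(m_1d_2-d_1)(m_2d_2-d_1)=1$ with positive factors. As $a/b>m_1$, this gives
\[\beta_{dd}>md_2(m_1d_2-d_1)\geq m/m_2>1.\]
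So Corollary \ref{logpos} and Lemma \ref{system} apply. The second row follows by exchanging the two coordinates. The only difference is the additional ray $D$, which is imaginary and has all its couplings $\beta$ equal to zero.
\end{proof}

The homogeneous components of these four series are polynomials in the entries of $f$, in $T^{\pm1}$, $h$ and $\ee^{-h}$. Whenever the series $f$ converges at $T$, they are therefore the Taylor series at $z=\infty$ and $z=0$ of the analytic functions defined by the same formulas.

\section{Double points and the cusp}\label{cusp}
\noindent Let first $0<T<\rho$ and let $p$ be real. By Lemma \ref{Ppos} we have $\partial^2\ell_1,\partial^2\ell_2>0$. The vector $m(\partial\ell_1,\partial\ell_2)$ tends to $(b,mb-a)$ as $p\to\infty$ and to $-(ma-b,a)$ as $p\to-\infty$. So $\ell_1$ and $\ell_2$ have minima at points $p_1$ and $p_2$. These are distinct because there is no cusp. We have $p_1<p_2$ for small $T$, as one sees at a point where $x$ and $y$ are small, and hence for all $T<\rho$.

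On $p>p_1$ the coordinate $\bar z$ has positive derivative. So $B$ and $C$ continue analytically, as functions of $1/\bar z$, along the corresponding real interval. By Pringsheim's theorem we conclude:
\begin{equation}\label{range}
\text{Proposition \ref{ends} holds with convergent series for $p>p_1$ and for $p'<p_2$.}
\end{equation}

\begin{lem}\label{realnode}
For $0<T<\rho$ there are $p'<p_1<p_2<p$ with $\gamma(p')=\gamma(p)$.
\end{lem}
\begin{proof}
For $p\geq p_2$ and $k=1,2$ let $q_k(p)\leq p_k$ be the point where $\ell_k$ takes the value $\ell_k(p)$. Then $q_1(p_2)<p_2=q_2(p_2)$. For large $p$ we have $q_1\sim-pb/(ma-b)$ and $q_2\sim-p(mb-a)/a$, so that $q_2<q_1$ because $N>0$. Hence $q_1=q_2$ somewhere.
\end{proof}

Suppose that $\zeta$ and $\zeta'=w\cdot\zeta$ have the same image in $\mathcal X$, and that Proposition \ref{ends} applies to them. Write $\bar\zeta'=r\cdot\bar\zeta$ and put
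\[\alpha=\log(1+1/\bar x)+B,\qquad\alpha'=\log(1+1/\bar y')+B'.\]
Equality of $X_2$ and of $X_1$ means $\bar x=r^{-a}\ee^{-\alpha}$ and $\bar y'=r^{-b}\ee^{-\alpha'}$. Hence $T=\bar x^a\bar y^b=r^N\ee^{-a\alpha-b\alpha'}$. We put
\[\mu=(a\alpha+b\alpha')/N,\qquad\tau=r\ee^{-\mu},\qquad\kappa=\alpha+a\mu,\qquad\kappa'=\alpha'+b\mu.\]
Then $T=\tau^N$, $\bar x=\tau^{-a}\ee^{-\kappa}$ and $\bar y'=\tau^{-b}\ee^{-\kappa'}$. The monomials occurring in $B,C$ and in $B',C'$ become
\[\bar\bx^d=\tau^{(Nd_2+a|\theta(d)|)/b}\,\ee^{|\theta(d)|\kappa/b},\qquad\bar\bx'^{\,d}=\tau^{(Nd_1+b\theta(d))/a}\,\ee^{\theta(d)\kappa'/a}.\]
The exponents of $\tau$ are positive integers. We arrive at
\begin{equation}\label{node}
\alpha=\log(1+\tau^a\ee^\kappa)+B,\qquad\alpha'=\log(1+\tau^b\ee^{\kappa'})+B',\qquad w=\tau\,\ee^{\mu+C+C'}.
\end{equation}
Conversely, every solution of \eqref{node} gives two points with the same image.

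Take the two logarithms and the individual terms of $B$ and $B'$ as unknowns. Then the first two equations form a system as in Lemma \ref{system}, because the self-couplings of the logarithms are $1+a^2/N$ and $1+b^2/N$. Its formal solution gives series $\zeta(\tau)$ and $w(\tau)$. The series $\alpha,\alpha',C,C'$ in $\tau$ have non-negative coefficients. The coefficients of $\tau^a$ and $\tau^b$ in $\log(w/\tau)$ are positive.

\begin{lem}\label{converge}
We have $\rho<1$. With $\tau_c=\rho^{1/N}$, the series $\alpha,\alpha',C,C'$ converge absolutely for $|\tau|\leq\tau_c$. On this disc $|w(\tau)|<1$, except possibly at $\tau=\tau_c$. Moreover $f$ and $h$ converge absolutely for $|T|=\rho$.
\end{lem}
\begin{proof}
Let $0<\tau<\tau_c$. By \eqref{range}, the double point of Lemma \ref{realnode} is a non-negative solution of \eqref{node} with $w<1$. By Lemma \ref{system} the formal solution converges and satisfies $\mu+C+C'<-\log\tau$. Letting $\tau$ increase, we get $\tau_c<1$, convergence at $\tau_c$, and $w(\tau_c)\leq1$. Since $a$ and $b$ are coprime, $|w(\tau)|<w(\tau_c)$ at all other points of the disc.

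The identities $P_1(\zeta)=\ee^{bC}$ and $P_2(\zeta')=\ee^{aC'}$, and also $\gamma(\zeta)=\gamma(\zeta')$, hold for small $\tau$. By analytic continuation they hold for $0<|\tau|<\tau_c$. So $P_1$ and $P_2$ stay bounded as $\tau\uparrow\tau_c$, at points which converge in the open positive quadrant. By Lemma \ref{Ppos} their coefficients converge absolutely at $T=\rho$, and so does $h$. The coefficients of $P_0$ and $P_3$ are obtained from \eqref{classical} by dividing by polynomials in $z$ with monomial leading coefficient.
\end{proof}

In particular the curve is defined, with non-zero extreme coefficients, for $0<|T|\leq\rho$, and \eqref{range} also holds at $T=\rho$. Let $Z$ be the set of triples $(T,z,w)$ with $0<|T|\leq\rho$ and $z,w\in\Cn^*$ such that
\[\frac{X_k(w\cdot\zeta)-X_k(\zeta)}{w-1}=0\qquad(k=0,\dots,3).\]
The points with $w=1$ are the cusps. Since $\mathcal X$ is a smooth surface, $Z$ is locally defined by two of these equations.

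\begin{lem}\label{allnodes}
The projection of $Z$ to $\{0<|T|\leq\rho\}$ is proper and has finite fibres. Every point of $Z$ with $|T|<\rho$ is given, up to exchanging $\zeta$ and $\zeta'$, by $\zeta(\tau)$ and $w(\tau)$ for some $\tau$ with $\tau^N=T$.
\end{lem}
\begin{proof}
For $\theta(d)<0$ we have $|\bx^d|=|T|^{d_1/a}|y|^{|\theta(d)|/a}$. So $P_0,P_1=1+O(|y|^{1/a})$ for small $y$, uniformly in $T$. Suppose that a point of $Z$ has $|y|,|y'|\leq\varepsilon_0$. The equations for $k=0,1$ show that $w^a$ and $w^b$, and hence $w$, are close to $1$. Then the divided difference for $k=1$ is $\xi\big(b+O(\varepsilon_0^{1/a})\big)$, which is not zero if $\varepsilon_0$ is small. In the same way, using $P_2\ee^{-ah}$ and $P_3\ee^{-bh}$, no point of $Z$ has $|x|,|x'|\leq\varepsilon_0$.

Let $T$ stay in a compact set. Then $X_1\to\infty$ exactly when $z$ tends to $0$ or $\infty$. So if one of $\zeta,\zeta'$ escapes, then both do, and by the above they go to opposite ends. But $\log|X_2|/\log|X_1|$ tends to $(mb-a)/b$ at one end and to $a/(ma-b)$ at the other. These limits differ since $N\neq0$. This proves properness. The fibres are compact analytic subsets of $(\Cn^*)^2$, hence finite.

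Now let $T\to0$. Once $|T|<\varepsilon_0^{a+b}$, every point has $|x|\leq\varepsilon_0$ or $|y|\leq\varepsilon_0$. After an exchange we may therefore assume $|x|>\varepsilon_0$ and $|y'|>\varepsilon_0$. Then $y,x'\to0$, so Proposition \ref{ends} applies and $B,B'\to0$. At the common image point $X_0$ and $X_3$ tend to infinity, while $X_1$ and $X_2$ are bounded away from zero. The equations of $\mathcal X$ force $X_1,X_2\to\infty$, that is, $\bar x,\bar y'\to\infty$. Thus $(\tau,\alpha,\alpha')$ is a small solution of \eqref{node}. By the implicit function theorem it is the formal one.

Over $0<|T|<\rho$, each irreducible component of $Z$ has dimension at least one. As the projection is proper with finite fibres, each component is a curve mapping onto the punctured disc. The points given by $\zeta(\tau)$ and $w(\tau)$, together with the exchanged ones, form a closed analytic subset of $Z$. It contains everything over small $T$, so it contains every component.
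\end{proof}

\begin{satz}\label{onecusp}
At every point $T\neq\rho$ of the circle $|T|=\rho$ the matrix $J$ is invertible and $f$ extends holomorphically. For $T=\rho$ the curve has exactly one cusp $z_c$. It is real and positive, and at $z_c$ we have $\partial^2\ell_1,\partial^2\ell_2>0$ and
\[\Delta:=\partial^2\ell_1\,\partial^3\ell_2-\partial^3\ell_1\,\partial^2\ell_2>0.\]
\end{satz}
\begin{proof}
Let $z_0$ be a cusp over $T_0$ with $|T_0|=\rho$. Then $(z_0,1)$ is an isolated common zero of two holomorphic functions of $(z,w)$, which depend continuously on $T$. Such zeros persist under perturbation. So $(T_0,z_0,1)$ is a limit of points of $Z$ with $|T|<\rho$. By Lemmas \ref{allnodes} and \ref{converge}, the corresponding values of $\tau$ tend to $\tau_c$. Hence $T_0=\rho$, and $z_0$ is the $z$-coordinate of $\zeta(\tau_c)$, which is positive.

At the other points of the circle, Lemma \ref{linear} and the implicit function theorem show that $f$ extends. Since $\rho$ is the radius of convergence, there must be a cusp over $T=\rho$. There $p_1=p_2=\log z_c$.

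Choose a real local coordinate $s$ at the cusp, increasing with $p$, such that
\[\ell_1=\text{const}+s^2,\qquad\ell_2=\text{const}+c_2s^2+c_3s^3+c_4s^4+\cdots.\]
Then $c_2>0$, and $\Delta$ is a positive multiple of $c_3$. For $s>0$, Proposition \ref{ends} and \eqref{range} give
\[\ell_2=\text{const}-\tfrac ab\ell_1+\log(1+\ee^{m\ell_1})+B.\]
Here $B$ is a sum of exponentials in $\ell_1$ with non-negative coefficients. So $d^2\ell_2/d\ell_1^2$ is bounded below by a positive constant for small $s>0$, and hence $c_3\geq0$. Likewise $d^2\ell_1/d\ell_2^2$ is bounded below by a positive constant for small $s<0$. If $c_3$ were zero, these two second derivatives would tend to $2c_4$ and $-2c_4/c_2^3$. They cannot both be positive.
\end{proof}

\section{The limit law}\label{limit}
\noindent We now put $v=\ee^\hbar$ and expand
\[f=\sum_{g\geq0}f_g(T)\hbar^{2g},\qquad\Omega_d=\sum_{g\geq0}\Omega_{d,g}\hbar^{2g},\qquad\Ob_d=\sum_{g\geq0}\Ob_{d,g}\hbar^{2g}.\]
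The vector studied so far is $f_0$. Let $t_c=\log\rho$, $\varepsilon=(t_c-t)^{1/2}$ and $\varphi=z_c/(z-z_c)$, and let $\gamma^c=(X^c_0,\dots,X_3^c)$ be the curve at $v=1$ and $T=\rho$. By Lemma \ref{linear} and Theorem \ref{onecusp}, the kernel of $J$ at $T=\rho$ is spanned by $V=\varphi\,\partial\gamma^c$. Its components $V_k=\varphi\,\partial X^c_k$ satisfy
\begin{equation}\label{values}
V_k=X_k^c\,\partial^2\ell_k,\qquad\partial V_k=\tfrac12X_k^c(\partial^3\ell_k-\partial^2\ell_k)\qquad\text{at }z=z_c\text{, for }k=1,2.
\end{equation}

\begin{lem}\label{poles}
The $f_g$ extend holomorphically to a punctured disc of radius larger than $\rho$, slit along $[\rho,\infty)$. Near $\rho$ they are convergent Laurent series in $\varepsilon$. There are constants $u_g$ such that
\[f_0=f_0(\rho)+u_0\varepsilon V+O(\varepsilon^2),\qquad f_g=u_g\varepsilon^{1-5g}V+O(\varepsilon^{2-5g})\quad(g\geq1).\]
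\end{lem}
\begin{proof}
By Lemma \ref{linear}(1), every solution of the linearized equations at $(t_c,f_0(\rho))$ has $\dot t=0$. So these solutions form the line spanned by $V$, and $F=0$ is a smooth curve near this point. Let $s$ be a coordinate on it with tangent vector $V$ at $s=0$. Differentiate the identity $\omega(\partial\gamma,\partial_s\gamma)=m^{-2}dt/ds$ at $s=0$ and $z=z_c$. By \eqref{values} this gives $d^2t/ds^2=-m^2\Delta/2\neq0$. So $\varepsilon$ is also a coordinate, which proves the claims for $f_0$. By Cramer's rule $\det J$ is a unit multiple of $dt/ds$. Hence $J^{-1}$ has a simple pole in $\varepsilon$, and the image of its residue lies in $\Cn V$.

We have $z^j\phi_1(t)*z^k\phi_2(t)=z^{j+k}\phi_1(t-mk\hbar)\,\phi_2(t+mj\hbar)$. So the first two relations of Lemma \ref{exchange} are polynomial equations in finitely many shifts of $f$. Their even part in $\hbar$ has the form
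\[F(t,f)+\sum_{j\geq1}\hbar^{2j}F_j=0,\]
where $F_j$ is a polynomial in $T^{\pm1}$, $f$ and its $t$-derivatives, with at most $2j$ derivatives in each monomial. The coefficient of $\hbar^{2g}$ expresses $Jf_g$ as a polynomial in $T^{\pm1}$, $f_0,\dots,f_{g-1}$ and their derivatives. With Theorem \ref{onecusp} this gives the analytic continuation.

Consider a monomial of this polynomial coming from $F_j$, where $F_0=F$. Let it have $r$ factors $\delta^{k_i}f_{g_i}$ with $(g_i,k_i)\neq(0,0)$. By induction on $g$, its order in $\varepsilon$ is at least
\[\sum_i(1-5g_i-2k_i)\geq r+j-5g.\]
The case $(r,j)=(1,0)$ is the term $Jf_g$ itself, and monomials with $r=0$ are bounded. So $Jf_g=O(\varepsilon^{2-5g})$. Applying $J^{-1}$ finishes the proof.
\end{proof}

\begin{pro}\label{painleve}
The series $u=\sum_gu_g\hbar^{2g}\varepsilon^{1-5g}$ satisfies the first Painlev\'e equation
\[u^2+\tfrac23m^2\hbar^2\,\delta^2u=\frac4{m^2\Delta}(t_c-t).\]
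With $\lambda=m^3\sqrt\Delta/3$ we have $u_0=-2/(m\sqrt\Delta)$ and $u_g=-2a_g(\lambda/16)^gu_0$.
\end{pro}
\begin{proof}
Give $\hbar^{2g}\varepsilon^j$ the weight $5g+j$, so that $\delta$ lowers weights by two. By Lemma \ref{poles}, $X_k=X_k^c+uV_k$ up to terms of weight at least two. The third relation of Lemma \ref{exchange} reads
\[\sinh(m\hbar\Pi)(X_1\otimes X_2)=0,\qquad\Pi=\partial\otimes\delta-\delta\otimes\partial-m^{-2},\]
where the two factors are multiplied after differentiation. We divide by $m\hbar$, put $z=z_c$ and collect the terms of weight at most zero. Since $\partial X_k^c$ vanishes at $z_c$, the operator $\Pi$ contributes
\[u\,\delta u\,(V_2\,\partial V_1-V_1\,\partial V_2)-m^{-2}X_1^cX_2^c.\]
For $j\geq1$, a term of $\hbar^{2j}\Pi^{2j+1}$ has weight at least $j$, unless $\delta^{2j+1}$ acts on a single factor. In that case it has weight at least $j-1$. So the only other contribution is
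\[\tfrac16m^2\hbar^2\,\delta^3u\,(V_2\,\partial^3X_1^c-V_1\,\partial^3X_2^c).\]
By \eqref{values} the two brackets equal $-X_1^cX_2^c\Delta/2$ and $-X_1^cX_2^c\Delta$. Thus
\[u\,\delta u+\tfrac13m^2\hbar^2\delta^3u=-\frac2{m^2\Delta}.\]
Integration gives the stated equation. No constant occurs, since all terms have weight two.

The coefficient of $z^0$ in $P_2$ is $\exp\sum_n[na]\,\Ob_{nD}T^n$, and $\varphi(0)=-1$. Therefore
\begin{equation}\label{ray}
\sum_{n\geq1}[na]\,\Ob_{nD}T^n=ah(\rho)+\frac am\,u+(\text{terms of weight}\geq2).
\end{equation}
At $\hbar=0$ the left side increases with $T$, so $u_0$ is the negative root of $u_0^2=4/(m^2\Delta)$. Write $u_g=u_0\lambda^gU_g$. The differential equation becomes $U_0=1$ and
\[\sum_{i=0}^gU_iU_{g-i}=\tfrac14(5g-4)(5g-6)\,U_{g-1}\qquad(g\geq1).\]
By the recursion in Theorem \ref{ise}, the solution is $U_g=-2a_g/16^g$.
\end{proof}

It remains to pass from $f$ to the individual Poincar\'e polynomials.

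\begin{pro}\label{coefficients}
Fix $k\geq0$ and $g\geq0$. For $\theta(d)=-k$ and $n=n(d)\to\infty$ we have
\[\Omega_{d,g}\sim\Ob_{d,g}\sim\frac{u_g\,z_c^k}{m\,\Gamma((5g-1)/2)}\;\rho^{-n}\,n^{5(g-1)/2}.\]
\end{pro}
\begin{proof}
We use the transfer theorem of singularity analysis \cite[Chapter VI]{fs}. For a function with the analytic properties of Lemma \ref{poles} and singular part $c\,\varepsilon^{1-5g}+O(\varepsilon^{2-5g})$, the coefficient of $T^n$ is $(c+o(1))\,\Gamma_n$, where
\[\Gamma_n=\rho^{-n}n^{(5g-3)/2}/\Gamma((5g-1)/2).\]
The coefficient of $\hbar^{2j}$ in $[l]$ is $O(|l|^{1+2j})$. So each factor $\hbar^2$ taken from a bracket gains $n^2$, whereas raising $g$ by one gains $n^{5/2}$. For $k=0$ the claim for $\Ob_{d,g}$ therefore follows from \eqref{ray} by induction on $g$.

For $k\geq1$ we use induction on $k$, and then on $g$. Let $c_j$ be the coefficient of $z^{-j}$ in $P_1$ at $v=1$ and $T=\rho$. Since $\varphi=\sum_{i\geq1}z_c^iz^{-i}$, Lemma \ref{poles} shows that the coefficient of $\hbar^{2g}\bx^d$ in $P_1$ is
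\begin{equation}\label{first}
\Big(\frac{u_g}m\sum_{j=0}^{k-1}(b-mj)\,c_j\,z_c^{k-j}+o(1)\Big)\Gamma_n.
\end{equation}
We compute it a second time from \eqref{lie}. The term with $r=1$ contributes $(b+o(1))\,n\Ob_{d,g}+o(\Gamma_n)$.

Let $2\leq r\leq k$. The ratio $|\theta(e)|/|e|$ increases with the slope of $e$. So $|d^i|\leq k|d^j|$ for $i<j$, and $|d^r|$ is of order $n$. All values of $\theta$ are bounded, so the argument of the $i$-th bracket is $O(|d^i|)$. By induction, the coefficient of $\hbar^{2g_i}$ in the $i$-th factor is
\[O\big(\rho^{-n(d^i)}|d^i|^{(5g_i-3)/2}\big).\]
Each of $d^1,\dots,d^{r-1}$ runs through finitely many lattice lines. The sum of $|d^i|^{(5g_i-3)/2}$ over $d^i$ converges if $g_i=0$, and it is $O(n^{(5g_i-1)/2})$ otherwise. Hence the terms with $g_r<g$ contribute $O(n^{-1/2}|\Gamma_n|)$, and dominated convergence applies to those with $g_r=g$.

Fix $d^1,\dots,d^{r-1}$ with sum $e$ and $\theta(e)=-j$. For large $n$ the part $d^r=d-e$ has strictly smaller slope than the others, and the argument of its bracket is $(b-mj)n+O(1)$. Summing over these tuples reproduces $c_j$, again by \eqref{lie}. By induction, the terms with $r\geq2$ thus add up to \eqref{first} with the summand $j=0$ omitted. What remains is $n\Ob_{d,g}\sim u_gz_c^k\,\Gamma_n/m$, as claimed.

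Finally consider \eqref{rational} on the strip $-k\leq\theta\leq0$. Since $\sum_{j\geq2}j^{-2}<1$, induction on $|d|$ gives $\chi_d=O(\rho^{-|d|/(a+b)})$ there. So $\Omega_{d,g}-\Ob_{d,g}$ is bounded by a power of $n$ times $\rho^{-n/2}$. This is negligible because $\rho<1$.
\end{proof}

We can now prove the main result.

\begin{satz}\label{main}
Let $m\geq3$, let $(a,b)$ be coprime with $mab-a^2-b^2>0$, and define $\sigma>0$ by $\sigma^2=m^3\sqrt{2\Delta}/3$, with $\Delta$ as in Theorem \ref{onecusp}. Fix $c\in\Zn^2$ and put $d=c+n(a,b)$. For large $n$ let $Y_n$ be the random variable which takes the value $i-\dim M_d$ with probability $b_i(d)/\chi_d$. Then
\[\frac{Y_n}{\sigma n^{5/4}}\longrightarrow\ISE\qquad(n\to\infty)\]
in distribution and with all moments.
\end{satz}
\begin{proof}
The odd moments of $Y_n$ vanish, and $\mathbb E\,Y_n^{2g}=(2g)!\,\Omega_{d,g}/\Omega_{d,0}$. Let $\theta(c)\leq0$. By Propositions \ref{painleve} and \ref{coefficients}, and since $\Gamma(-1/2)=-2\sqrt\pi$, we get
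\[\mathbb E\,Y_n^{2g}\sim\frac{(2g)!\,4\sqrt\pi\,a_g}{\Gamma((5g-1)/2)}\Big(\frac\lambda{16}\Big)^gn^{5g/2}=(\sqrt2\lambda)^g\,n^{5g/2}\;\mathbb E\,\ISE^{2g}.\]
Here $\sqrt2\lambda=\sigma^2$. As $\ISE$ is determined by its moments, convergence in distribution follows.

For $\theta(c)\geq0$ we transpose and apply this result to the direction $(b,a)$. The two constants $\sigma$ agree, since both describe the case $c=0$.
\end{proof}

\begin{kor}\label{local}
Let $i_n$ be even integers with $(i_n-\dim M_d)/(\sigma n^{5/4})\to x\neq0$. Then
\[b_{i_n}(d)\sim\frac{2\varrho(x)}{\sigma}\;\frac{\chi_d}{n^{5/4}}.\]
\end{kor}
\begin{proof}
By the hard Lefschetz theorem, the even Betti numbers are monotone on each side of the middle degree. So $b_{i_n}(d)$ lies between their averages over the two adjacent windows of length $\varepsilon_0\sigma n^{5/4}$. Apply Theorem \ref{main} to these averages and let $\varepsilon_0\to0$.
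\end{proof}

\begin{bei}
\end{bei}
\noindent Let $a=b=1$. The exponents of $z$ in $X_1$ are $1/m$ and $1/m-1$. At the cusp their weighted mean is zero, which determines the weights. We find $\partial^2\ell_1=(m-1)/m^2$ and $\partial^3\ell_1=-(m-1)(m-2)/m^3$. For $\ell_2$ the sign of the third derivative is reversed. Hence
\[\Delta=\frac{2(m-1)^2(m-2)}{m^5},\qquad\sigma^2=\frac23(m-1)\sqrt{m(m-2)}.\]
We have $\mathbb E\,\ISE^2=\sqrt{\pi/8}$. So for $m=3$ the cohomological degree on the smooth varieties $M_{(n,n+1)}$ has variance asymptotic to $\sqrt{2\pi/3}\;n^{5/2}$. As a check, the case $g=0$ of Proposition \ref{coefficients} gives $\chi_{(n,n)}\sim\frac1{m-1}\sqrt{\frac m{2\pi(m-2)}}\,n^{-5/2}\rho^{-n}$, which is the known asymptotic formula \cite{glmmn}.

\begin{bem}
\end{bem}
\begin{itemize}
\item The limit law has kurtosis $\mathbb E\,\ISE^4/(\mathbb E\,\ISE^2)^2=56/(5\pi)$, so it is not Gaussian. By \cite{cj} its tails decay like $\exp(-\frac34\,10^{1/3}x^{4/3})$ on the logarithmic scale.
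\item By \cite{bou}, the expansion of $\Ob_d$ in $\hbar$ is, after normalization, the genus expansion of log Gromov--Witten invariants of a surface with an insertion of the top Hodge class. Proposition \ref{coefficients} thus also describes these invariants in fixed genus and large degree.
\item Our estimates are not uniform in $(a,b)$ and $c$. We expect the same limit law for all sequences of dimension vectors whose slopes stay in a compact part of $(m_1,m_2)$, but we have not proved this. Whether Corollary \ref{local} holds at $x=0$ also remains open.
\end{itemize}

\end{document}
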